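\documentclass{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{openproblem}{Open Problem}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\opt}{OPT}
\DeclareMathOperator{\vol}{vol}
\newcommand{\eps}{\varepsilon}
\newcommand{\mdsp}{\textsc{Maximum Vertex-Disjoint Shortest Paths}}
\newcommand{\lbr}{\textsc{Length-Bounded Routing}}

\title{Tight Approximation Bounds for Almost Shortest Paths\\ with Congestion Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \mdsp, one wants to connect as many terminal pairs as possible by disjoint shortest paths. Bentert, Fomin, and Golovach [STACS '25] showed that the best approximation ratio for this problem is essentially $\sqrt n$. The problem remains polynomially hard if every vertex may be used by a constant number of paths, and almost polynomially hard if the paths may be arbitrarily long.

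We show that in undirected graphs the hardness disappears when both requirements are relaxed, however slightly. For every constant $c\ge2$ and every $\eps\in(0,1]$, we give a randomized $\eps^{-1/c}\log^{O(1)}n$-approximation in which each vertex lies on at most $c$ paths and each path is at most $1+\eps$ times longer than a shortest path. The algorithm also handles arbitrary prescribed length bounds and the edge version of the problem. If the length bounds are not polynomially related, it loses the logarithm of their spread. Hence, polylogarithmic approximation with congestion two, achieved by Chuzhoy and Li [FOCS '12] for paths of unrestricted length, is possible with an arbitrarily small increase in length. Finally, we prove that the exponent $1/c$ is optimal for every $c\geq 2$ unless NP $\subseteq$ BPP.
\end{abstract}

\section{Introduction}

Connecting terminal pairs by paths that are both disjoint and short is a basic routing task. Eilam-Tzoreff~\cite{ET98} introduced the version in which every path has to be a shortest path. For a fixed number of pairs, it can be solved in polynomial time in undirected graphs~\cite{Loc21} and, by very recent work, also in directed graphs with positive lengths~\cite{Ami26,CQW26,LRS26}.

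When the number of pairs is large, one asks to connect as many of them as possible. This is the problem \mdsp. Following Chitnis, Thomas, and Wirth~\cite{CTW24}, Bentert, Fomin, and Golovach~\cite{BFG25} determined its approximability: a greedy algorithm achieves the ratio $\sqrt n$, and the ratio $n^{1/2-\delta}$ is NP-hard for every $\delta>0$, already in undirected graphs with unit lengths. Guruswami et al.~\cite{GKRSY03} had earlier proved a similar lower bound for edge-disjoint paths of bounded length. In this paper, we ask how much one has to give up in order to route nearly as many pairs as the optimum. We consider the following more general problem, where the \emph{congestion} $c$ is a constant.

\begin{center}
\fbox{\begin{minipage}{.92\textwidth}
\lbr{} with congestion $c$\\[3pt]
\begin{tabular}{@{}p{1.2cm}p{.86\textwidth}@{}}
\emph{Input:} & An undirected $n$-vertex graph $G$, edge lengths $w\colon E(G)\to\mathbb Q_{\ge0}$, terminal pairs $(s_1,t_1),\dots,(s_k,t_k)$ with $s_i\neq t_i$, and bounds $L_1,\dots,L_k\in\mathbb Q_{\geq 0}$.\\
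\emph{Task:} & For as many $i\in[k]$ as possible, choose an $s_i$-$t_i$-path of length at most $L_i$ such that every vertex lies on at most $c$ chosen paths.
\end{tabular}
\end{minipage}}
\end{center}

We denote the optimum by $\opt_c$. \mdsp{} is the case where $c=1$ and $L_i=\dist(s_i,t_i)$. An \emph{$\alpha$-approximation with stretch $1+\eps$} connects at least $\opt_c/\alpha$ pairs with congestion $c$, but it may use paths of length up to $(1+\eps)L_i$.

Without length bounds, the effect of congestion is well understood. Building on work of Rao and Zhou~\cite{RZ10}, Andrews~\cite{And10}, and Chuzhoy~\cite{Chu12}, Chuzhoy and Li~\cite{CL16} obtained a polylogarithmic approximation with edge congestion two. Chekuri and Ene~\cite{CE13} obtained one with constant vertex congestion. Unless NP has randomized quasi-polynomial-time algorithms, a polylogarithmic loss is necessary for every constant congestion~\cite{ACGKTZ10}, and congestion one does not even allow the ratio $2^{\log^{1-\delta}n}$~\cite{CKN21}. Setting all lengths to zero shows that these lower bounds apply to our problem for any stretch.

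Much less is known once lengths matter. Randomized rounding respects the length bounds, but for constant $c$ it only gives the ratio $n^{O(1/c)}$~\cite{BS00,RT87}. The polylogarithmic algorithms send the paths through an expander embedded in the graph and thereby abandon the routes of the fractional solution. Running them on the union of randomly rounded paths bounds the average length of their output, but this argument only gives polylogarithmic stretch. Hop-constrained oblivious routing also has polylogarithmic stretch~\cite{GHZ21}. To the best of our knowledge, no subpolynomial ratio was known for any combination of constant congestion and constant stretch. In directed graphs, no such ratio is possible even without length bounds, under a standard complexity assumption~\cite{CGKT07}.

\medskip\noindent\textbf{Our results.}
We give an $\eps^{-1/c}\log^{O(1)}n$-approximation with stretch $1+\eps$ for every congestion $c\ge2$ (Theorem~\ref{thm:main}). In particular, a polylogarithmic fraction of the optimum of \mdsp{} can be routed with congestion two along paths that are within a factor $1+1/\log n$ of shortest. Here we assume that the positive length bounds are polynomially related, as is the case for shortest paths in unweighted graphs. In general, we lose an additional factor logarithmic in their spread. The same result holds for edge congestion (Corollary~\ref{cor:edge}).

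We complement the algorithm by showing that the factor $\eps^{-1/c}$ cannot be replaced by $\eps^{-1/c+\delta}$ (Theorem~\ref{thm:hard}). The same reduction shows that the problem is polynomially hard for stretch one. Thus, neither relaxation can be dropped, and the dependence on $\eps$ is tight. We make no attempt to optimize the power of the logarithm. Table~\ref{tab} gives an overview.

\begin{table}[t]
\centering
\caption{Approximation ratios in undirected graphs. The main new result is bold.}
\label{tab}
\medskip
\begin{tabular}{c|c|c}
Stretch & Congestion $1$ & Constant congestion $c\geq 2$\\\hline
$1$ & $\sqrt n$, exponent optimal~\cite{BFG25} & $n^{\Theta(1/c)}$ (\cite{BS00,CGKT07}, Theorem~\ref{thm:hard})\\\hline
$1+\eps$ & no $2^{\log^{1-\delta}n}$~\cite{CKN21} & \textbf{\boldmath$\eps^{-1/c}\log^{O(1)}n$, exponent $1/c$ optimal}\\\hline
unbounded & no $2^{\log^{1-\delta}n}$~\cite{CKN21} & polylogarithmic~\cite{CE13,CL16}
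\end{tabular}
\end{table}

The algorithm starts from short paths with logarithmic congestion and changes them only where they collide. We partition their union into connected regions with polylogarithmically many boundary edges such that every region without a terminal contains a grid minor of polylogarithmic order. These regions serve as switches in an auxiliary network that offers several reserved detours for every edge between two such regions. We then sample the paths, and a sampled path takes a detour only where it meets a region needed by too many others. A detour may be long, but it is taken rarely, so the expected extra length is an $\eps$-fraction of the total.

Several ingredients go back to earlier work. Contracting sets with small boundary and restarting whenever the contraction can be improved is due to Andrews~\cite{And10} and Chuzhoy~\cite{Chu12}, and the latter also connects clusters by packing Steiner trees. Splitting a highly connected graph into random layers is the approach of Rao and Zhou~\cite{RZ10}. Grid minors have long been used for routing with congestion two~\cite{CKS04,Kle98}, and decompositions into many subgraphs of large treewidth were studied by Chekuri and Chuzhoy~\cite{CC13}. What is new is that the switches are local and cover the graph, and that the detours and the original paths together still respect the congestion bound.

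\section{Preliminaries}

We write $[x]=\{1,\dots,x\}$. All graphs are undirected, and auxiliary graphs may have parallel edges. A vertex set is \emph{connected} if it induces a connected subgraph. The \emph{congestion} of a family of paths is the largest number of its paths through one vertex. A \emph{model} of a graph $F$ consists of disjoint connected \emph{branch sets}, one for each vertex of $F$, such that adjacent vertices have branch sets joined by an edge.

The guarantees of our algorithms hold in expectation. The phrase \emph{with high probability} means with probability at least $1-n^{-d}$ for a constant $d$ of our choice. We use the following known results. In each of them, the input has size $n^{O(1)}$, and the stated objects can be computed in polynomial time with high probability.

\begin{proposition}[Karger~\cite{Kar99}]\label{p:karger}
A weighted graph with minimum cut at least $\mu$ has $n^{O(x/\mu)}$ cuts of weight at most $x$. If the edges of a graph with edge connectivity $\Omega(\lambda\log n)$, for a sufficiently large hidden constant, are distributed independently and uniformly among $\lambda$ layers, then every layer receives between a $1/(2\lambda)$ and a $3/(2\lambda)$ fraction of every cut.
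\end{proposition}

\begin{proposition}[\cite{AR98,LLR95,RT87}]\label{p:flow}
Let $F$ and $H$ be graphs on the same vertex set such that every cut of $F$ is at most $\alpha\geq1$ times the same cut of $H$. Then the ends of each edge of $F$ can be joined by a path in $H$ such that every edge of $H$ lies on $O(\alpha\log n)$ of these paths.
\end{proposition}

\begin{proposition}[Rao and Zhou~\cite{RZ10}]\label{p:rz}
Consider terminal pairs in a graph with edge connectivity $\Omega(\log^5n)$, for a sufficiently large hidden constant. If a multicommodity flow of total value $x$ sends at most one unit per pair and per edge, then $x/\log^{O(1)}n$ pairs can be connected by edge-disjoint paths.
\end{proposition}

Parallel edges and repeated terminals cause no difficulty in Proposition~\ref{p:rz}, since they can be removed by replacing every vertex with a large clique.

\begin{proposition}[Cheriyan and Salavatipour~\cite{CS07}]\label{p:trees}
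Let $Z$ be an independent set in a graph. If no set of fewer than $\kappa$ vertices outside $Z$ separates two vertices of $Z$, then there are $\Omega(\kappa/\log n)$ trees that all contain $Z$ and are otherwise vertex-disjoint.
\end{proposition}

\begin{proposition}[Chen et al.~\cite{CKLRSV07}]\label{p:confluent}
Suppose that some vertices of a graph are sinks and that all other vertices can simultaneously send one unit of flow to the sinks such that every vertex, including the sinks, handles at most $x$ units. Then the vertices can be partitioned into connected sets, each consisting of one sink and at most $O(x\log n)$ other vertices.
\end{proposition}

The next statement combines the polynomial grid-minor theorem with an approximation algorithm for treewidth.

\begin{proposition}[\cite{CC16,FHL08}]\label{p:grid}
Given a graph and an integer $g$, one can find a model of the $g\times g$ grid or a tree decomposition with bags of size $g^{O(1)}$.
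\end{proposition}

\begin{proposition}[Plotkin, Rao, and Smith~\cite{PRS94}]\label{p:prs}
For every $h$ and $\eta\in(0,1)$, there is a number $q=(h\eta^{-1}\log n)^{O(1)}$ with the following property. In any $N$-vertex graph, one can find a model of $K_h$ with at most $q$ vertices in total, or a set of at most $\eta N$ vertices whose deletion leaves components with at most $q$ vertices each.
\end{proposition}

The original form of Proposition~\ref{p:prs} gives, for any $\ell$, a model of $K_h$ whose branch sets have radius $O(\ell\log n)$ or a balanced separator of size $O(N/\ell+\ell h^2\log n)$. Such a model can be pruned to $O(h^2\ell\log n)$ vertices. Our form follows by choosing $\ell=\Theta(\eta^{-1}\log n)$ and recursing on all components with more than $q=\Theta(\ell^2h^2\log n)$ vertices.

\section{Hardness of Approximation}

We begin with the lower bound, which explains the ratio that we aim for. The reduction adapts the layered construction that Chuzhoy et al.~\cite{CGKT07} used for directed graphs. As in the reduction by Bentert et al.~\cite{BFG25}, every pair has a unique shortest path, and an input graph determines which of these paths may meet.

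\begin{theorem}\label{thm:hard}
Let $c\ge2$ and $\delta>0$ be constants. Unless NP $\subseteq$ BPP, no algorithm running in time polynomial in the input size and $1/\eps$ achieves the ratio $\eps^{-1/c+\delta}\,n^{o(1)}$ with congestion $c$ and stretch $1+\eps$. Under the same assumption, no polynomial-time algorithm achieves the ratio $n^{1/(3c+4)-\delta}$ with congestion $c$ and stretch one. Both statements hold for unit lengths and $L_i=\dist(s_i,t_i)$, even if the algorithm is compared with $\opt_1$.
\end{theorem}

\begin{proof}
Let $\gamma>0$ be sufficiently small. It is NP-hard to distinguish whether a graph $F$ with vertex set $[N]$ has an independent set of size $N^{1-\gamma}$ or none of size $\lceil N^\gamma\rceil$~\cite{Zuc07}. We may assume that $N$ is large. Let
\[
L=\lceil 8(c+1)N^c\ln(eN)\rceil+1\qquad\text{and}\qquad Y=\mathbb Z_{LN}\times\mathbb Z_{LN^2}.
\]
A \emph{point} is a pair $(z,y)$ with $y\in Y$ and a \emph{level} $z\in\{0,\dots,L\}$. For each $i\in[N]$ and $y\in Y$, the points $(z,y+z\cdot(i,i^2))$ with $0\le z\le L$ form a \emph{line} of \emph{direction} $i$. Every point lies on exactly one line of each direction.

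We start with a disjoint union of paths, one for each line, with one vertex for each point of the line. The two ends of each path form a terminal pair. Independently for each point with $0<z<L$, we choose uniformly at random $\lfloor N/(c+1)\rfloor$ disjoint \emph{groups} of $c+1$ directions. For each group that is a clique in $F$, we identify the corresponding $c+1$ vertices at this point. The resulting graph has $n=N^{3c+4+o(1)}$ vertices.

Consider a path with at most $L$ edges between the ends of a line of direction $i$. It advances by one level in each step. The directions $i_1,\dots,i_L$ of its edges satisfy $\sum_z i_z=Li$ and $\sum_z i_z^2=Li^2$, and the moduli are large enough that these equations hold over the integers. Hence $\sum_z(i_z-i)^2=0$ and the path is the line itself. For $\eps=1/(2L)$, every solution with stretch $1+\eps$ therefore consists of lines.

If $F$ has an independent set of size $N^{1-\gamma}$, then the lines with these directions are vertex-disjoint and $\opt_1\ge N^{1-\gamma}|Y|$.

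Now assume that $F$ has no independent set of size $\lceil N^\gamma\rceil$. By the Erd\H{o}s--Szekeres bound on Ramsey numbers, any $\rho=\lceil N^\gamma\rceil^c$ vertices of $F$ contain a clique of size $c+1$. Fix a set $S$ of $2\rho|Y|$ lines. If $x$ lines of $S$ pass through a point, then their directions contain at least $(x-\rho)/(c+1)$ disjoint cliques of size $c+1$. Summing over the points of one level gives at least $\rho|Y|/(c+1)$ cliques.

A fixed set of $c+1$ directions is a group at a given point with some probability $\pi\ge N^{-c}$, and two disjoint sets are both groups with probability $\pi\cdot O(N^{-c})$. Since $c\ge2$, inclusion--exclusion shows that at least one of $r\le N$ disjoint cliques is a group with probability at least $rN^{-c}/2$. If this happens for one of the cliques above, then $S$ has congestion $c+1$. Thus, $S$ has congestion at most $c$ with probability at most
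\[
\exp\Bigl(-\frac{(L-1)\rho|Y|}{2(c+1)N^c}\Bigr)\le(eN)^{-4\rho|Y|}.
\]
There are at most $(eN)^{2\rho|Y|}$ choices for $S$. So with probability $1-o(1)$, every solution with congestion $c$ connects fewer than $2\rho|Y|$ pairs.

The gap between the two cases is at least $N^{1-(c+2)\gamma}$. As $\eps^{-1/c}=N^{1+o(1)}$ and $n=N^{3c+4+o(1)}$, both claims follow for sufficiently small $\gamma$.
\end{proof}

\section{Regions and Cables}\label{sec:structure}

In this section, we build the network of detours. Edge lengths play no role here.

Fix an integer $D$ with $2\le D\le n^{O(1)}$. We call a number \emph{small} if it is at most $(D\log n)^{O(1)}$ with an absolute constant in the exponent. A \emph{path system} is a family of paths, each with at least one edge, that has congestion at most $D$ and covers at most $n$ vertices. When we consider a path system, $G$ denotes the union of its paths. Note that $G$ has maximum degree at most $2D$.

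For $S\subseteq V(G)$, let $\partial(S)$ be the number of edges leaving $S$ plus the number of path ends in $S$, counted with multiplicity. Every nonempty set satisfies $\partial(S)\ge1$, and $\partial(S)$ is the sum of the values of the components of $G[S]$. If we represent each path end by an edge to one new vertex, then $\partial$ becomes a cut function. Hence
\begin{equation}\label{eq:posi}
\partial(A\setminus S)+\partial(S\setminus A)\le\partial(A)+\partial(S)\qquad\text{for all }A,S\subseteq V(G).
\end{equation}
We use the following small parameters, which are chosen in this order:
\[
j=\lceil\log_2n\rceil+4,\quad \mu=\log^{O(1)}n,\quad \kappa=\Theta(\mu D\log^2n),\quad a=8\kappa D,\quad g=\max\{2a+1,\,40j^4\}.
\]
The value of $\mu$ depends only on $n$ and is specified in the proof of Lemma~\ref{lem:cables}. The constant in $\kappa$ is sufficiently large.

An \emph{atom partition} is a partition of $V(G)$ into connected sets $A$ with $\partial(A)\le a$, called \emph{atoms}. The partition into single vertices is an example. We first show that atoms can be grouped so that every group has a small boundary and every group without a path end contains a large grid.

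\begin{lemma}\label{lem:regions}
There is a small number $W$ with the following property. Given a path system and an atom partition, one can compute in polynomial time with high probability a partition of $V(G)$ into connected unions of atoms, called \emph{regions}, such that every region $R$ satisfies $\partial(R)\le W$ and contains a path end or a model of the $g\times g$ grid whose branch sets are unions of atoms.
\end{lemma}

\begin{proof}
Let $\tau=g^{O(1)}$ be the bound on the bag size in Proposition~\ref{p:grid} and let $b=2\tau a$. Let $q$ be given by Proposition~\ref{p:prs} for $h=g^2$ and $\eta=1/(8b^2)$. We maintain a partition of $V(G)$ into connected unions of atoms of two kinds. A \emph{cell} $Y$ satisfies $\partial(Y)\le b$. A \emph{core} $Y$ satisfies $\partial(Y)\le qb$ and contains a grid model as in the statement. Initially, every atom is a cell.

We first show that in any connected union $Y$ of atoms, we can either find such a grid model or partition $Y$ into at most $2b\,\partial(Y)$ cells. Contract the atoms of $Y$ and apply Proposition~\ref{p:grid}. Assume that it returns a tree decomposition, which we root. At most $\partial(Y)$ atoms contain a path end or an end of an edge leaving $Y$. We mark one bag for each of them and close the set of marked bags under lowest common ancestors, as in the construction of protrusion decompositions~\cite{FLSZ19}. At most $2\partial(Y)$ bags are marked, and every component of the tree without the marked bags is adjacent to at most two of them.

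Each of the at most $2\tau\partial(Y)$ atoms in marked bags becomes a cell. Every component of the rest of $Y$ contains no path end and has all its neighbors in at most two marked bags. Its value of $\partial$ is therefore at most $2\tau a=b$, and it also becomes a cell. Each such component has an edge to an atom in a marked bag, so there are at most $2\tau a\,\partial(Y)$ of them. This gives at most $2b\,\partial(Y)$ cells in total.

Next, suppose that some $N$ cells have a union $U$ with $N>4b\,\partial(U)$. We show how to decrease the number of cells. Contract these cells and apply Proposition~\ref{p:prs} to the graph induced by them. A model of $K_{g^2}$ on at most $q$ cells is a new core. Otherwise, we obtain a set of at most $\eta N$ deleted cells. We partition $U$ into the individual deleted cells and the components of the rest. Each part $Y$ is connected and consists of at most $q$ cells. Every edge between two parts is incident with a deleted cell, and hence
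\[
\sum_Y\partial(Y)\le\partial(U)+2b\eta N.
\]
We apply the procedure above to each part. If it finds a grid model in some part, then we make this part a core and leave all other cells unchanged. Otherwise, it partitions $U$ into at most $2b\,\partial(U)+4b^2\eta N<N$ cells. In every case, the number of cells decreases.

To look for such a set $U$, we give each cell a supply of one unit and each edge between two sets of the partition a capacity of $4b$. A core can absorb any amount of flow, and each path end can absorb $4b$ units. If not all supply can be absorbed, then a minimum cut yields $N$ cells whose union $U$ satisfies $N>4b\,\partial(U)$. So after at most $n$ improvements, all supply is absorbed.

We now declare the cores and the cells containing path ends to be sinks, and we stop each flow path at its first sink. Every cell or core handles at most $1+4qb^2$ units. Proposition~\ref{p:confluent} groups the cells around the sinks into connected sets with $O(qb^2\log n)$ cells each. These sets are the regions, and they satisfy $\partial(R)\le W$ for some $W=O(qb^3\log n)$.
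\end{proof}

A region containing a path end is a \emph{terminal region}, and every other region is a \emph{hub}. Since a hub is connected, we can extend its branch sets atom by atom until they cover it. We call the resulting $g^2$ sets its \emph{tiles}, and we speak of rows, columns, and adjacent tiles as in the grid.

For each hub and each $i\in[\kappa]$, we fix an edge between the first tile of row $2i-1$ and the first tile of row $2i$. Its end in row $2i-1$ is a \emph{port}, and the two tiles are the \emph{tiles of this port}. Let $G^+$ arise from $G$ by adding, for each hub $R$, a vertex $z_R$ adjacent to the $\kappa$ ports of $R$. We call the partition into regions \emph{linked} if no set of fewer than $\kappa$ vertices of $G$ separates two of the vertices $z_R$ in $G^+$.

\begin{lemma}\label{lem:linked}
Given a path system with $k$ paths, one can compute in polynomial time with high probability subsystems with at least $k/2$ paths in total, such that paths in different subsystems are vertex-disjoint, together with a linked partition into regions for each subsystem.
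\end{lemma}

\begin{proof}
We process one system at a time, starting with single vertices as atoms. We apply Lemma~\ref{lem:regions} and test by minimum-cut computations whether the result is linked. Suppose that a set $X\subseteq V(G)$ with $|X|<\kappa$ separates $z_R$ from $z_{R'}$. Each of the two hubs has a port whose entire row avoids $X$. These two rows lie in different components $S$ and $S'$ of $G-X$. Both components contain at least $g$ whole atoms, and at most $2\kappa D$ edges leave each of them.

First assume that both $S$ and $S'$ contain at least $6\kappa D$ path ends. We discard the at most $\kappa D$ paths meeting $X$ and split the remaining paths into those inside $S$ and all others. The two new systems are vertex-disjoint and have at least $2\kappa D$ paths each. We process both from scratch. If any split occurs, then all final systems have at least $2\kappa D$ paths. So there are at most $k/(2\kappa D)$ splits, and at most $k/2$ paths are discarded overall.

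Otherwise, we may assume that $\partial(S)\le8\kappa D=a$. We construct an atom partition with fewer atoms. As long as some atom $A$ satisfies $\partial(A\setminus S)>\partial(A)$, we replace $S$ by $S\setminus A$. By~\eqref{eq:posi}, this decreases $\partial(S)$, and it never removes an atom that is contained in $S$. Afterwards, we take as new atoms the components of $S$ and the components of $A\setminus S$ for all old atoms $A$. This is again an atom partition.

At least $g$ old atoms inside $S$ disappear. The set $S$ has at most $a$ components. If an old atom $A$ meets $S$, then each component of $A\setminus S$ has an edge to $S$, so there are at most $a$ such components in total. Since $g>2a$, the number of atoms decreases. We then apply Lemma~\ref{lem:regions} again. This happens at most $n$ times per system.
\end{proof}

From now on, we fix a path system with a linked partition. A \emph{wire} is a path in $G$ between ports of two different hubs, and we view it as an edge between these hubs. A wire may pass through any region and may do so many times.

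\begin{lemma}\label{lem:wires}
If there are at least two hubs, then one can compute in polynomial time with high probability pairwise vertex-disjoint wires that form a $\mu$-edge-connected graph on the set of all hubs.
\end{lemma}

\begin{proof}
By Proposition~\ref{p:trees}, the graph $G^+$ has $\Omega(\kappa/\log n)$ trees that contain all vertices $z_R$ and are otherwise disjoint. It suffices to show that any $O(D\log n)$ of them, for a suitable constant, contain disjoint wires forming a connected graph on the hubs. Repeating this $\mu$ times with different trees proves the lemma.

Suppose that the wires chosen so far divide the hubs into $N\ge2$ connected classes. Take an unused tree, identify the vertices $z_R$ within each class, and let $Q$ be a spanning tree of the result. Deleting the $N$ class vertices from $Q$ leaves subtrees of $G$. In each subtree $K$, we mark the $r_K$ ports that are adjacent in $Q$ to a class vertex. Since $Q$ is a tree, $\sum_K(r_K-1)=N-1$.

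Root $K$ and take a deepest vertex whose subtree contains at least two marks. This subtree contains at most $2D+1$ marks. We join two of them by a path, delete the subtree, and repeat. This yields at least $(r_K-1)/(2D+1)$ disjoint wires in $K$. Together with their edges to the class vertices, all the new wires are edge-disjoint paths in the tree $Q$, so they form a forest on the classes. Hence $N-1$ decreases by at least a $1/(2D+1)$ fraction, and a single class remains after $O(D\log n)$ trees.
\end{proof}

The wires are highly connected, but they need not reflect the large cuts of $G$. We repair this by adding a matching. Let $\Gamma$ be the graph on the hubs that has one edge for each edge of $G$ between two different hubs. Its maximum degree is at most $W$.

\begin{lemma}\label{lem:cables}
One can compute in polynomial time with high probability two graphs $H$ and $T$ on the set of hubs with the following properties.
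\begin{enumerate}
\item The edges of $H$, called \emph{links}, are pairwise vertex-disjoint wires together with the edges of a matching $M$ of $\Gamma$.
\item Every edge of $T$ has a \emph{cable}, which consists of $j$ paths in $H$ between its ends. All paths of all cables are pairwise edge-disjoint in $H$.
\item Every edge $f$ of $\Gamma$ has a path $\pi(f)$ in $T$ between its ends. Every edge of $T$ lies on a small number of these paths.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that there are at least two hubs, and we take the wires from Lemma~\ref{lem:wires}. Mark each edge of $\Gamma$ independently with probability $1/(4W)$, and let $M$ consist of the marked edges that share no end with another marked edge. Every edge belongs to $M$ with probability at least $1/(8W)$. This event depends on fewer than $2W$ marks, and each mark affects fewer than $2W$ such events. So among any $y$ edges, there are at least $y/(4W^2)$ whose events are independent. With $\beta=1/(32W^3)$, the Chernoff bound shows that fewer than $\beta y/2$ of the $y$ edges belong to $M$ with probability at most $e^{-\beta y/8}$.

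We claim that every cut of $H$ is at least $\beta/2$ times the same cut of $\Gamma$. Give weight $1$ to the wires and weight $\beta$ to the edges of $\Gamma$. The resulting weighted graph has minimum cut at least $\mu$. Consider a cut of weight $x$ containing $y$ edges of $\Gamma$. If $\beta y\le x/2$, then the cut contains at least $\beta y$ wires. Otherwise, the claim fails for this cut with probability at most $e^{-x/16}$. By Proposition~\ref{p:karger} and a union bound, the claim holds with high probability if $\mu$ is at least a large multiple of $\log n$.

Next, we distribute the links randomly among $\lambda$ layers, where $\lambda$ is specified below. If $\mu=\Omega(\lambda\log^5n)$ is large enough, then by Proposition~\ref{p:karger} the cuts of any two layers differ by a factor of at most three, and Proposition~\ref{p:rz} applies to every layer. Let $T$ be a copy of the first layer. Every cut of $\Gamma$ is at most $4\lambda/\beta$ times the same cut of $T$, so Proposition~\ref{p:flow} gives the paths $\pi(f)$.

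To build the cables, we create $j$ terminal pairs for each edge of $T$. Since $H$ has at most $n$ edges, there are at most $jn$ pairs. We process the layers one after another. By Proposition~\ref{p:flow}, each pair that is not yet connected can send $\Omega(1/(j\log n))$ units of flow in the current layer, and all of them can do so simultaneously. By Proposition~\ref{p:rz}, we can connect a $1/(j\log^{O(1)}n)$ fraction of these pairs by edge-disjoint paths in this layer. Hence all pairs are connected after $\lambda=j\log^{O(1)}n$ layers. Note that $\lambda$, and therefore $\mu$, depends only on $n$.
\end{proof}

\section{Approximation}

In this section, we use the cables to round a path system and then derive the approximation algorithm. We keep the notation of Section~\ref{sec:structure}.

A path in $H$ is not yet a path in $G$, because consecutive links may end at different vertices of a hub. To describe the intermediate objects, we allow artificial edges, called \emph{jumps}, between any two vertices of the same hub. A \emph{route} is a path consisting of edges of $G$ and jumps. The next lemma removes all jumps from one hub. The main difficulty is that wires belonging to other routes may run through the hub in an arbitrary way.

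\begin{lemma}\label{lem:switch}
Let $R$ be a hub and consider at most $j$ routes whose ends lie outside $R$. Suppose that each link is owned by at most one of these routes and that, for each route, every edge with an end in $R$ is an edge of one of its links or a jump between ends of its links. Then one can compute in polynomial time new routes with the same ends that have no jumps in $R$ and have congestion at most two on $R$. Each new route uses only edges of the corresponding old route and edges of $G[R]$.
\end{lemma}

\begin{proof}
We first delete parts of the routes so that most tiles of $R$ become free. Let $m=4j^2$. A route that has no jump in $R$ and meets at most $2m$ tiles of $R$ is retained entirely. We follow any other route from its start until it reaches an end of a jump in $R$ or has met $m$ tiles of $R$, and we do the same from its other end. The two traversed pieces are disjoint. We retain them and delete the part between them. We call the two stopping vertices \emph{loose ends}. There are at most $2j$ loose ends, and the retained routes and pieces meet at most $2mj=8j^3$ tiles, which we call \emph{dirty}.

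We assign \emph{start tiles} to each loose end $x$ as follows.
\begin{itemize}
\item[(a)] If $x$ is an end of a jump of its route and an end of a wire owned by its route, then $x$ is a port. Its start tiles are the two tiles of this port.
\item[(b)] If $x$ is an end of a jump of its route but not of type (a), then it is an end of an edge of $M$ owned by its route. Its only start tile is the tile containing $x$.
\item[(c)] Otherwise, its start tiles are the $m$ tiles met by its piece.
\end{itemize}
Each start tile contains a vertex of the piece or a neighbor of such a vertex. The loose ends of type (a) are distinct ports, since the wires are disjoint. There is at most one loose end of type (b), since $M$ is a matching.

As $g\ge40j^4\ge4j(8j^3+2)$, there is a block of $4j\times4j$ tiles that avoids the first column and all dirty tiles. In particular, it contains no start tile. The block consists of a central $2j\times2j$ block $Z$ and $j$ concentric cycles of tiles around $Z$.

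We claim that the grid of tiles contains disjoint paths to $Z$, one from a start tile of each loose end. Suppose not. We add a source for each loose end, adjacent to its start tiles, and apply Menger's theorem. This gives a set $I$ of loose ends and a set $Y$ of tiles with $|Y|<|I|\le2j$ such that $Y$ meets every path from a start tile of $I$ to $Z$. Some row and some column through $Z$ avoid $Y$. Therefore, both the row and the column of each start tile of $I$ meet $Y$. So $I$ has at most $|Y|^2<m$ start tiles and contains no loose end of type (c). Moreover, the start tiles of $I$ occupy at most $|Y|$ rows. However, $r$ loose ends of type (a) occupy $2r$ rows, and there is at most one loose end of type (b). Thus the start tiles of $I$ occupy at least $|I|$ rows, a contradiction.

We assign a different concentric cycle to each route that was cut. The two grid paths of its loose ends both meet this cycle. Hence its two retained pieces, the tiles of these two paths, and the tiles of the cycle together contain a new route of the required form.

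It remains to bound the congestion on $R$. We call a use of a vertex \emph{red} if the vertex lies in a tile of one of the route's two grid paths, and \emph{blue} otherwise. The grid paths are disjoint, so every vertex has at most one red use. A vertex in a tile that is not dirty has at most one blue use, because the cycles are disjoint. A blue use of a vertex $v$ in a dirty tile comes from a retained route or piece. If $v$ is not on a wire owned by this route, then it is an end of the route's edge of $M$, and the route has a jump at $v$. In that case, $v$ is a loose end of type (b) and the use is red. So $v$ lies on a wire owned by the route. Since the wires are disjoint, $v$ has at most one blue use.
\end{proof}

We can now prove our rounding theorem.

\begin{theorem}\label{thm:round}
Let $c\ge2$ and $\eps\in(0,1]$. Given a path system with $k$ paths of length at most $L$ each, one can compute in randomized polynomial time a subfamily of expected size at least $\eps^{1/c}k/(D\log n)^{O(1)}$ and, for each path $P$ in it, a path $P'$ with the same ends such that the paths $P'$ have congestion at most $c$ and satisfy $w(P')\le w(P)+\eps L$.
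\end{theorem}

\begin{proof}
By Lemma~\ref{lem:linked}, we may assume that the system has a linked partition, as the subsystems can be treated independently within their own unions. We apply Lemma~\ref{lem:cables} and assume that these randomized constructions succeed.

\medskip\noindent\emph{Supports.}
A \emph{border edge} is an edge of $G$ between two regions. We define a set $\sigma(f)$ of regions for each border edge $f$. If $f$ joins two hubs, then $\sigma(f)$ consists of all regions that contain a vertex of some link in a cable of $\pi(f)$. Otherwise, $\sigma(f)$ consists of the two regions joined by $f$. Note that $\sigma(f)$ contains these two regions in both cases.

Every wire that meets a region also uses an edge leaving it. So each region meets at most $W+1$ links and hence at most $W+1$ cables. By Lemma~\ref{lem:cables}, there is a small number $\Lambda\ge W$ such that every region belongs to at most $\Lambda$ of the sets $\sigma(f)$. A path \emph{claims} the regions containing its ends and all regions in $\sigma(f)$ for its border edges $f$. Every region is claimed by at most $D\Lambda+W\le C$ paths, where $C=2D\Lambda$ is small.

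Let $\vol(R)$ be the total length of the edges of $G$ with an end in $R$. Since $G$ is the union of the paths,
\begin{equation}\label{eq:vol}
\sum_R\vol(R)\le2kL.
\end{equation}

\medskip\noindent\emph{Sampling.}
Let $\theta=\eps/(40C)$. We sample each path independently with probability $p=\theta^{1/c}/C$. A region is \emph{crowded} if more than $c$ sampled paths claim it. A border edge is \emph{disturbed} if one of its two regions is crowded. Given that a path $P$ is sampled, each region claimed by $P$ is crowded with probability at most $(pC)^c=\theta$, and so each border edge of $P$ is disturbed with probability at most $2\theta$. We discard sampled paths for three reasons, without changing the set of crowded regions.

First, we discard $P$ if one of its ends lies in a crowded region or if it has a disturbed edge incident with a terminal region. There are at most $2k$ terminal regions. They are incident with at most $2kW$ border edges, each of which lies on at most $D$ paths. So the expected number of these paths is at most $p(2k\theta+4kWD\theta)\le3C\theta pk$.

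Second, we discard $P$ if its \emph{surcharge}
\[
x(P)=\sum_{f\in E(P)\text{ disturbed}}\ \sum_{R\in\sigma(f)}\vol(R)
\]
exceeds $\eps L$. For each region $R$, there are at most $D\Lambda$ pairs of a path $P$ and a border edge $f$ of $P$ with $R\in\sigma(f)$. By~\eqref{eq:vol}, the expected total surcharge of the sampled paths is at most $p\cdot2\theta\cdot D\Lambda\cdot2kL=2C\theta pkL$. So we discard at most $2C\theta pk/\eps$ paths in expectation. The first two steps together lose at most $5C\theta pk/\eps=pk/8$ paths in expectation.

Third, we discard all paths if some region is claimed by more than $j$ sampled paths. Given that $P$ is sampled, this happens with probability at most $n(pC)^j/j!\le n2^{1-j}\le1/8$. Altogether, at least $3pk/4$ paths remain in expectation, which is the claimed number.

\medskip\noindent\emph{Rerouting.}
Every disturbed edge $f$ of a remaining path $P$ joins two hubs, so $\pi(f)$ is defined. We say that $P$ \emph{needs} the cables of $\pi(f)$. All paths that need a cable claim the hubs at its ends, and hence there are at most $j$ of them. We give each of them a different one of the $j$ paths in the cable, and it owns the links on that path. Thus, every link has at most one owner.

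The border edges of $P$ divide it into subpaths, each of which lies within one region. We delete the disturbed edges and the subpaths incident with them. In place of a disturbed edge $f$, we follow $\pi(f)$ along the links that $P$ owns. Whenever two consecutive pieces of the result do not meet, their ends lie in a common hub, and we join them by a jump. We shorten the resulting walk to a route. This route has the same ends as $P$ and meets only regions claimed by $P$. Each of its edges with an end in a crowded region is an edge of one of its links or a jump between ends of its links.

We now process the hubs one after another. In a hub that is not crowded, we replace each jump by an arbitrary path inside the hub and shorten the resulting walks to routes. In a crowded hub, we apply Lemma~\ref{lem:switch} to the at most $j$ routes that meet it. Processing a hub adds only edges inside this hub, and only to routes that already meet it. So the assumptions of the lemma remain valid for all hubs that are processed later. In the end, each route is a path $P'$ in $G$.

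A region that is not crowded is met by at most $c$ of these paths. In a crowded hub, the congestion is at most $2\le c$ by Lemma~\ref{lem:switch}. In a crowded terminal region, the paths only use vertices of their own wires, so the congestion is at most one. Finally, every edge of $P'$ is an edge of $P$ or has an end in a region of $\sigma(f)$ for some disturbed edge $f$ of $P$. Hence $w(P')\le w(P)+x(P)\le w(P)+\eps L$.
\end{proof}

It remains to supply a path system. Let $\Delta\ge2$ be an upper bound on the ratio of any two positive length bounds $L_i$.

\begin{theorem}\label{thm:main}
For every constant $c\ge2$ and every $\eps\in(0,1]$, \lbr{} with congestion $c$ admits a randomized $(\eps^{-1/c}\log^{O(1)}n\cdot\log\Delta)$-approximation with stretch $1+\eps$. The running time is polynomial in the input size and $1/\eps$.
\end{theorem}

\begin{proof}
If $L_i>0$, then we call an $s_i$-$t_i$-path \emph{admissible} if the integers $\lfloor nw(e)/(\eps L_i)\rfloor$ sum to at most $n/\eps$ over its edges $e$. If $L_i=0$, then the admissible paths are those of length zero. Every path of length at most $L_i$ is admissible, and every admissible path has length at most $(1+\eps)L_i$.

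We compute a maximum multicommodity flow on admissible paths that sends at most one unit per pair and at most $c$ units through each vertex. This is a linear program of polynomial size: for each pair, we use one copy of every vertex for each possible value of the rounded length. Its value is at least $\opt_c$.

Each pair independently picks at most one path, with probabilities given by the flow. For a suitable $D=O(\log n)$, we delete all picked paths containing a vertex that lies on more than $D$ picked paths. By the Chernoff bound, a picked path is deleted with probability at most $1/2$. We group the remaining pairs into $O(\log\Delta)$ classes such that the bounds within a class are all zero or differ by a factor of at most two, and we keep a largest class. This gives a path system with $\Omega(\opt_c/\log\Delta)$ paths in expectation.

Let $L$ be twice the largest bound in this class. All paths in the system have length at most $L$, and $L\le4L_i$ for each of its pairs. Theorem~\ref{thm:round} yields the required number of paths with congestion $c$ and lengths at most $(1+\eps)L_i+\eps L\le(1+5\eps)L_i$. Replacing $\eps$ by $\eps/5$ completes the proof.
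\end{proof}

For \mdsp{} with unit lengths or polynomially bounded integer lengths, we have $\log\Delta=O(\log n)$. If all pairs have the same bound, then $\Delta=2$ for arbitrary lengths.

The result carries over to edge congestion. We attach a new pendant edge of length zero to each terminal of each pair and pass to the line graph, where adjacent edges $e$ and $e'$ are joined by an edge of length $(w(e)+w(e'))/2$. An $s_i$-$t_i$-path gives a path of the same length between the two pendant edges. Conversely, the vertices of such a path in the line graph are edges of $G$ that contain an $s_i$-$t_i$-path of at most the same length.

\begin{corollary}\label{cor:edge}
Theorem~\ref{thm:main} also holds, with $n+k$ in place of $n$, if the congestion is measured on edges instead of vertices.
\end{corollary}

\section{Conclusion}

We studied how the approximability of \mdsp{} changes when disjointness and shortness are relaxed. In undirected graphs, congestion two and stretch $1+\eps$ suffice for a polylogarithmic ratio, and neither relaxation suffices on its own. For every constant congestion $c\ge2$, the price of a small stretch is $\eps^{-1/c}$, and this exponent is optimal unless NP $\subseteq$ BPP.

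Our power of $\log n$ is large, mainly because of the grid-minor theorem. Moreover, the ratio of Chuzhoy and Li depends only on the number of pairs, whereas ours depends on $n$ and, for widely spread length bounds, on $\Delta$. This leaves the following question.

\begin{openproblem}
Does \lbr{} admit an $\eps^{-1/2}\log^{O(1)}k$-approximation with congestion two and stretch $1+\eps$ for arbitrary lengths and length bounds?
\end{openproblem}

\end{document}
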